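\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\bL}{\mathbb L}
\newcommand{\ploc}{\pi_1^{\rm loc}}
\newcommand{\preg}{\pi_1^{\rm reg}}

\title{The fundamental groups of log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the local fundamental group of a four-dimensional log canonical singularity, and of an isolated log canonical singularity in each dimension at least five. For isolated singularities the bound five is optimal. The singularities are cut out by elements of a multi-section ring of a toric variety, and their canonical modules are computed by adjunction.
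\end{abstract}

\maketitle

\section{Introduction}

This paper determines which groups are local fundamental groups of log canonical singularities.

All varieties are defined over $\mathbb C$. Let $x$ be a point of a normal variety $X$, and let $B$ be a small conical neighbourhood of $x$. We put
\[
\ploc(X,x)=\pi_1(B\setminus\{x\}),\qquad
\preg(X,x)=\pi_1(B\setminus{\rm Sing}\,X).
\]
The first group is the fundamental group of the link, and it is finitely presented. The two groups agree at an isolated singular point.

We call $X$ \emph{log canonical} if $K_X$ is $\mathbb Q$-Cartier and all discrepancies are at least $-1$. No boundary divisor is allowed. The \emph{dual complex} of an isolated log canonical singularity is the dual complex of the divisors of discrepancy $-1$ on a log resolution. Up to PL homeomorphism it does not depend on the resolution \cite[Proposition~11]{dFKX}.

\begin{Remark}
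For log terminal singularities both groups are finite, by a theorem of Braun \cite{Br}. For arbitrary normal singularities there is no restriction: Kapovich and Koll\'ar \cite{KK} realized every finitely presented group by an isolated threefold singularity.
\end{Remark}

The log canonical case lies between these two. Koll\'ar \cite{Ko} found log canonical threefold singularities whose groups are cyclic extensions of surface groups. Building on his construction, Figueroa and Moraga obtained the following.

\begin{Theorem}[Figueroa--Moraga \cite{FM}]
\leavevmode
\begin{enumerate}
\item Every surface group is the local fundamental group of a log canonical threefold singularity.
\item A free group of rank at least two is not the local fundamental group of an isolated log canonical threefold singularity.
\item Every finitely generated free group is the local fundamental group of a log canonical fourfold singularity.
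\end{enumerate}
\end{Theorem}

They also treat, in dimension four, groups arising from $3$-manifolds that embed in $\mathbb R^4$. These works leave open whether log canonicity restricts the fundamental group at all once the dimension may grow. Our main result says that it does not.

\begin{Theorem}\label{Main}
Let $G$ be a finitely presented group.
\begin{enumerate}
\item There is a four-dimensional log canonical singularity $x\in X$ with $\omega_X\simeq\cO_X$ and $\ploc(X,x)\simeq G$.
\item For every $n\ge5$ there is an $n$-dimensional isolated log canonical singularity $x\in X$ with $\omega_X\simeq\cO_X$ and $\ploc(X,x)\simeq G$.
\item If $r\ge7$, no isolated log canonical singularity of dimension at most four has local fundamental group $\mathbb Z^r$.
\end{enumerate}
\end{Theorem}

We do not discuss non-isolated threefold singularities. Parts (1) and (2) follow from the next theorem. For a compact manifold $M$, let $\widehat M$ be the space obtained by attaching a separate cone to each component of $\partial M$.

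\begin{Theorem}\label{Mfd}
Let $M$ be a compact connected stably parallelizable smooth manifold of dimension $n-1\ge2$, possibly with boundary. Then there is an $n$-dimensional normal singularity $x\in X$ with the following properties.
\begin{enumerate}
\item $X$ is log canonical and $\omega_X\simeq\cO_X$.
\item $\preg(X,x)\simeq\pi_1(M)$ and $\ploc(X,x)\simeq\pi_1(\widehat M)$.
\item If $\partial M=\emptyset$, then the singularity is isolated and its dual complex is homeomorphic to $M$.
\end{enumerate}
\end{Theorem}

The construction can be written in terms of the multi-section ring
\[
T(P;D_1,\dots,D_s)=\bigoplus_{n_1,\dots,n_s\ge0}
H^0\Big(P,\cO_P\big(\textstyle\sum_i n_iD_i\big)\Big)t_1^{n_1}\cdots t_s^{n_s}
\]
of a normal projective variety $P$. Suppose that this ring is Noetherian and that a positive combination of the $D_i$ is ample. Kurano \cite[Theorem~1.3]{Ku} proved that the class of its canonical module is the image of $K_P+\sum_iD_i$. He computes the canonical sheaf of a bundle over $P$ and carries the result across a subset of codimension two.

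Like ours, this computation requires no positivity of the individual $D_i$. We take $P$ toric and divide its boundary into $s$ parts $D_1,\dots,D_s$. Then $K_P+\sum_iD_i\sim0$ for \emph{every} such partition, while the topology of $D_1\cap\dots\cap D_s$ can be prescribed. We perturb the equations of the $D_i$ by terms of higher degree with respect to one more divisor $L$, which is ample.

\begin{Remark}
The strategy of placing a reducible Calabi--Yau variety as an exceptional divisor is due to Koll\'ar \cite{Ko}. In \cite{Ko} and \cite{FM} that variety has normal crossings, whereas ours is locally a product of normal crossing varieties. Partitions of the toric boundary into \emph{nef} divisors are familiar from the work of Batyrev and Borisov \cite{BB}.
\end{Remark}

\section{Examples}

The first two examples deduce Theorem~\ref{Main} (1) and (2) from Theorem~\ref{Mfd}.

\begin{Example}
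Write $G=\langle g_1,\dots,g_p\mid r_1,\dots,r_q\rangle$. Let $M_0$ be the connected sum of $p$ copies of $S^1\times S^2$, and represent the relators by disjoint embedded circles in $M_0$. Let $M$ be the complement of disjoint open tubular neighbourhoods of these circles. It is a connected orientable $3$-manifold, so it is parallelizable.

The space $\widehat M$ is obtained from $M_0$ by collapsing each of the $q$ solid tori to a point. Up to homotopy, this attaches a $2$-cell along each relator. Hence $\pi_1(\widehat M)\simeq G$, which proves Theorem~\ref{Main} (1).
\end{Example}

\begin{Example}
Let $n\ge5$, and embed a finite connected $2$-complex $K$ with $\pi_1(K)\simeq G$ in $\mathbb R^n$. Let $M$ be the boundary of a smooth regular neighbourhood of $K$. Since $K$ has codimension at least three, $M$ is connected and $\pi_1(M)\simeq G$. Being a two-sided hypersurface of $\mathbb R^n$, it is stably parallelizable. This proves Theorem~\ref{Main} (2).
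\end{Example}

\begin{Example}
By Theorem~\ref{Mfd}, every closed connected orientable $3$-manifold is the dual complex of an isolated log canonical fourfold singularity with the same fundamental group. No embedding in $\mathbb R^4$ is needed.
\end{Example}

\section{Proof of Theorem~\ref{Mfd}}

We keep $M$ and $n$ as in the theorem. The first step is to encode $M$ in a fan.

Let $\Sigma$ be a finite simplicial complex whose vertices are coloured by $1,\dots,s$. We call a simplex \emph{rainbow} if all $s$ colours occur in it, and we write $\cF(\Sigma)$ for the poset of rainbow simplices. For a simplex $\beta$, let $\beta_i$ be its face of colour $i$.

The colouring defines a simplicial map $\chi:|\Sigma|\to\Delta$ to the $(s-1)$-simplex. Let $b$ be the barycentre of $\Delta$. Then $\chi^{-1}(b)$ is a polyhedral complex with one cell
\[
\beta\cap\chi^{-1}(b)\simeq\beta_1\times\dots\times\beta_s
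\]
for each rainbow simplex $\beta$. It is therefore PL homeomorphic to the order complex $|\cF(\Sigma)|$.

\begin{Lemma}\label{stellar}
Let $\Sigma'$ be the stellar subdivision of $\Sigma$ at a simplex $\tau$. Give the new vertex $w$ the colour of a vertex $u$ of $\tau$. Then there is a PL homeomorphism $|\cF(\Sigma')|\to|\cF(\Sigma)|$ compatible with all subcomplexes of $\Sigma$ and their induced subdivisions.
\end{Lemma}

\begin{proof}
The combinatorial type of $\Sigma'$ does not depend on the position of $w$, so we place $w$ very close to $u$. Then the old map $\chi$ sends each vertex of $\Sigma'$ close to the vertex of $\Delta$ given by its colour. A simplex of $\Sigma'$ that is not rainbow misses $\chi^{-1}(b)$, while a rainbow simplex meets it in an interior point. Thus $\Sigma'$ induces a polyhedral subdivision of $\chi^{-1}(b)$ with face poset $\cF(\Sigma')$.
\end{proof}

We regard a simplicial fan as a simplicial complex on its set of rays. For a cone $\beta$, the corresponding orbit is $O(\beta)$ and its closure is $V(\beta)$. Given a colouring, $D_i$ denotes the sum of the invariant prime divisors of colour $i$.

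\begin{Lemma}\label{fan}
For some $s\ge2$ there are a smooth projective toric variety $P$ of dimension $d=n+s-1$, a colouring of its fan $\Sigma$, a primitive integral linear form $\eta$ and an ample divisor $L$ with the following properties.
\begin{enumerate}
\item Each cone lies in $\{\eta\ge0\}$ or in $\{\eta\le0\}$.
\item The poset of rainbow cones in $\{\eta\ge0\}$ has a connected component $\cF$ with $(|\cF|,|\cF^0|)\simeq(M,\partial M)$. Here $\cF^0$ consists of the members of $\cF$ lying in $\{\eta=0\}$.
\item All the divisors $L+D_i$ are ample.
\item There is $\gamma\in\cF\setminus\cF^0$ such that $V(\gamma)$ is a curve with $L\cdot V(\gamma)=1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S$ be the boundary of the cross-polytope in $\mathbb R^d$, let $\eta$ be the last coordinate, and put $S^+=S\cap\{\eta\ge0\}$. For large $s$, the manifold $M$ embeds neatly in a disc of dimension $d-1$ with trivial normal bundle. Triangulating \cite{Mu}, we get a PL embedding $M\times\Delta\subset S^+$ that meets $\partial S^+$ exactly in $\partial M\times\Delta$.

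Subdivide $S$ and $\Delta$ so that $M\times\Delta$ is a subcomplex and its projection to $\Delta$ is simplicial \cite[Chapter~2]{RS}. Replace $\Delta$ by one maximal simplex of its subdivision. Colour the vertices of $M\times\Delta$ by the projection, and colour the other vertices arbitrarily. Since $M\times{\rm int}\,\Delta$ is open in $S^+$, the set $M\times\{b\}$ is a connected component of $\chi^{-1}(b)\cap S^+$.

Move each vertex slightly within its face of the cross-polytope to make it rational. We obtain a complete simplicial fan $\Sigma_0$ satisfying (1) and (2). By Lemma~\ref{stellar}, these two properties survive star subdivisions.

The next step is standard; compare \cite{DP}. Let $\mathcal H$ be the arrangement of hyperplanes spanned by the walls of $\Sigma_0$. For each $H\in\mathcal H$ in turn, subdivide at $H$ the two-dimensional cones whose rays lie strictly on opposite sides of $H$. Each such subdivision lowers the number of these cones. The resulting fan $\Sigma_1$ refines the fan $\Sigma_{\mathcal H}$ of the arrangement, which is projective and refines $\Sigma_0$.

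Star subdivisions give projective morphisms. So $\Sigma_1$ is projective over $\Sigma_0$, hence over $\Sigma_{\mathcal H}$, and hence is projective. Further star subdivisions make it smooth \cite[Theorem~11.1.9]{CLS}. Call the resulting variety $P'$, let $D_i'$ be its coloured divisors, and choose an ample divisor $L'$ on it.

Finally, take a $d$-dimensional cone $\tau\in\cF$. Let $\sigma:P\to P'$ be the blow-up of the point $V(\tau)$, with exceptional divisor $E$ and new ray $w$, coloured as in Lemma~\ref{stellar}. Then $D_i=\sigma^*D_i'-m_iE$ with $m_i\ge0$. For $k\gg0$, the divisor $L=k\sigma^*L'-E$ and all the $L+D_i$ are ample.

Since $d-s\ge2$, we can delete two rays from $\tau$ and keep it rainbow. Adding $w$ gives a cone $\gamma\in\cF\setminus\cF^0$ such that $V(\gamma)$ is a line in $E$. This proves (4).
\end{proof}

Let $f_i\in H^0(P,\cO_P(D_i))$ be the equation of $D_i$. Choose general sections $a_i\in H^0(P,\cO_P(L+D_i))$, with zero divisors $A_i$. Consider the elements
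\[
(f_i-a_it)\,t_i\in T(P;L,D_1,\dots,D_s)\qquad(i=1,\dots,s),
\]
where $t$ is the variable belonging to $L$. Put
\[
\pi:\bL={\rm Spec}_P\bigoplus_{k\ge0}\cO_P(kL)t^k\longrightarrow P,
\]
and let $Z=\{t=0\}$ be the zero section. Then $f_i-a_it$ is a section of $\pi^*\cO_P(D_i)$. We define
\[
Y=\{f_1-a_1t=\dots=f_s-a_st=0\}\subset\bL,\qquad W=Y\cap Z .
\]
Thus $W=D_1\cap\dots\cap D_s$ is the union of the $V(\beta)$ with $\beta$ rainbow. Its components are the $V(\alpha)$ where $\alpha$ has exactly one ray of each colour.

By Bertini's theorem, $Y\setminus W$ is smooth of dimension $n$, and $\sum_iD_i+\sum_iA_i$ has simple normal crossings. Take $y\in W\cap O(\beta)$, and put $J=\{i\mid a_i(y)=0\}$. Choose analytic coordinates on $P$ that include local equations $x_v$ of the divisors $V(v)$ for $v\in\beta$, and local equations $z_i$ of $A_i$ for $i\in J$. Absorbing units into the $x_v$, we find that $Y$ is given near $y$ by
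\begin{equation}\label{model}
\prod_{v\in\beta_i}x_v=t\quad(i\notin J),\qquad
\prod_{v\in\beta_i}x_v=tz_i\quad(i\in J),
\end{equation}
the remaining coordinates being free.

A \emph{meridian} of a component of $W$ is a small loop in $Y\setminus W$ around a general point of that component. We write $A$ for the pull-back of $\sum_iA_i$ to $Y$.

\begin{Lemma}\label{local}
\leavevmode
\begin{enumerate}
\item $Y$ is a normal local complete intersection, and $W$ is a reduced Cartier divisor on it.
\item The pair $(Y,W+A)$ is log canonical near $W$.
\item Every $y\in W$ has arbitrarily small neighbourhoods $U$ such that $\pi_1(U\setminus W)$ is generated by meridians.
\end{enumerate}
\end{Lemma}

\begin{proof}
The scheme $W$ is reduced of codimension $s+1$ in $\bL$. So $Y$ is a local complete intersection, and it is smooth at the smooth points of $W$. Serre's criterion gives (1).

Let $Y_0$ be the affine variety defined by (\ref{model}). It is normal for the same reason. Eliminating the $z_i$, we see that $Y_0\setminus\{t=0\}$ is the product of an affine space and the torus
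\begin{equation}\label{torus}
\Big\{\prod_{v\in\beta_i}x_v=t\ne0\quad(i\notin J)\Big\}.
\end{equation}
Hence $Y_0$ is a toric variety, and $t\prod_{i\in J}z_i=0$ is a reduced invariant divisor on it. Now (2) follows from \cite[Proposition~11.4.24]{CLS}.

The equations (\ref{model}) are homogeneous for suitable positive weights. If $U$ is a small weighted ball, $U\setminus W$ is therefore homotopy equivalent to the torus (\ref{torus}). Taking the winding numbers of $t$ and of the $x_v$ identifies its fundamental group with
\[
\Big\{(m,(m_v))\ \Big|\ \sum_{v\in\beta_i}m_v=m\ \text{ for all } i\notin J\Big\}.
\]
For $\alpha\subset\beta$, the meridian of $V(\alpha)$ has $m=1$, has $m_v=1$ for $v\in\alpha$, and has $m_v=0$ otherwise. These vectors generate the group.
\end{proof}

We now define the singularity. Let $C={\rm Spec}\,T(P;L)$, with vertex $o$. The proper map $\bL\to C$ contracts $Z$ to $o$ and is an isomorphism elsewhere. By Lemma~\ref{fan} (1), the form $\eta$ defines a morphism $h:P\to\mathbb P^1$. Let
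\[
\rho:Y\longrightarrow X
\]
be the Stein factorization of $Y\to C\times\mathbb P^1$. Then $X$ is normal, $\rho$ is an isomorphism outside $W$, and $\dim\rho(W)\le1$.

The set
\[
W_0=\bigcup_{\beta\in\cF\setminus\cF^0}V(\beta)
\]
is connected, because $M\setminus\partial M$ is. It is a connected component of $W\cap h^{-1}(0)$, so it is the fibre of $\rho$ over a point $x\in X$. We discard the components of $X$ that do not contain $x$.

The computation of the canonical module resembles that in the proof of \cite[Theorem~1.3]{Ku}. On the bundle $\bL$ we have $\omega_\bL=\pi^*\cO_P(K_P+L)$ and $\cO_\bL(Z)=\pi^*\cO_P(-L)$. By adjunction,
\begin{equation}\label{can}
\omega_Y(W)\simeq\pi^*\cO_P\Big(K_P+\sum_iD_i\Big)\Big|_Y\simeq\cO_Y .
\end{equation}
Since $\rho(W)$ has codimension at least two in $X$, a generator of this sheaf gives a generator of $\omega_X$. Hence $\omega_X\simeq\cO_X$ and
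\begin{equation}\label{crepant}
K_Y+W=\rho^*K_X .
\end{equation}
By Lemma~\ref{local} (2), $X$ is log canonical. This proves Theorem~\ref{Mfd} (1).

The components of $W$ have discrepancy $-1$, so $X$ is singular at every point of $\rho(W)$. Thus ${\rm Sing}\,X=\rho(W)$.

\medskip

We turn to the fundamental groups. Embed $C$ in an affine space, with $o$ at the origin and with norm $\|\cdot\|$. For small $\varepsilon>0$, let $N$ be the connected component of $\{|h|^2+\|\cdot\|^2<\varepsilon^2\}\subset Y$ that contains $W_0$. Then $B=\rho(N)$ is a conical neighbourhood of $x$, and both $N$ and $N\cap W$ deformation retract to $W_0$; see \cite{Du}. We have
\[
N\cap W=\bigcup_{\beta\in\cF}V(\beta)_\varepsilon,\qquad
V(\beta)_\varepsilon=V(\beta)\cap\{|h|<\varepsilon\}.
\]

Each $V(\beta)_\varepsilon$ is connected and simply connected. Indeed, the flow of a one-parameter subgroup that scales $h$ shows that it is homotopy equivalent to $V(\beta)\setminus h^{-1}(\infty)$. This is a toric variety with a fixed point, so \cite[Theorem~12.1.10]{CLS} applies. In particular, the meridians of each component of $N\cap W$ form a single conjugacy class in $\pi_1(N\setminus W)$.

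\begin{Lemma}\label{meridian}
All meridians are trivial in $\pi_1(N\setminus W)$.
\end{Lemma}

\begin{proof}
First let $\beta\in\cF\setminus\cF^0$ have $s+1$ rays. Two of them, say $v$ and $v'$, have the same colour $i$. The variety $V(\beta)\subset W_0$ has dimension $n-2\ge1$. The ample divisor $A_i$ meets it, and is transversal to all orbits. So there is a point $y_\beta\in O(\beta)\cap A_i$. After eliminating variables in (\ref{model}), $Y$ is near $y_\beta$ the product of $\mathbb C^{n-3}$ and
\[
\{x_vx_{v'}=tz_i\}.
\]
The locus $t\ne0$ of this model is $\mathbb C^*\times\mathbb C^{n-1}$. Consequently:
\begin{itemize}
\item[($*$)] a loop in $Y\setminus W$ near $y_\beta$ is determined up to free homotopy by the winding number of $t$.
\end{itemize}
In particular, the two components of $W$ containing $V(\beta)$ have conjugate meridians.

Next let $\beta\in\cF\setminus\cF^0$ be arbitrary, and choose a ray $v\in\beta$ with $\eta(v)>0$. Any two minimal rainbow faces of $\beta$ can be joined by exchanging one ray at a time, in such a way that the union of two consecutive faces always contains $v$. To do so, bring in $v$ first and remove it last. So all components of $W$ containing $V(\beta)$ have conjugate meridians. Since $W_0$ is connected and meets every component of $N\cap W$, all meridians are conjugate.

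It remains to show that one of them is trivial. Let $\gamma$ be as in Lemma~\ref{fan} (4), and choose a minimal rainbow face $\alpha\subset\gamma$ with $\alpha\notin\cF^0$. Put $\bL^\times=\bL\setminus Z$. Along $O(\alpha)$, both $Y$ and $W$ are smooth, and $t$ identifies the normal bundle of $W$ in $Y$ with $\bL|_{O(\alpha)}$. A tubular neighbourhood gives a homomorphism
\[
\theta:\pi_1(\bL^\times|_{O(\alpha)})\longrightarrow\pi_1(N\setminus W)
\]
that sends the class of the fibre to a meridian.

The kernel of the surjection $\pi_1(\bL^\times|_{O(\alpha)})\to\pi_1(\bL^\times|_{V(\alpha)})$ is normally generated by small loops around the divisors $\bL^\times|_{V(\beta)}$, where $\beta\supset\alpha$ has $s+1$ rays. We may take such a loop near $y_\beta$ and with $t$ constant. By ($*$), it is killed by $\theta$. Hence $\theta$ factors through $\pi_1(\bL^\times|_{V(\alpha)})$.

The class of the fibre is trivial in this last group. Indeed, $V(\alpha)$ contains the rational curve $V(\gamma)$, on which $L$ has degree one, so $\bL^\times|_{V(\gamma)}$ is homotopy equivalent to $S^3$.
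\end{proof}

By Lemmas~\ref{local} (3) and \ref{meridian}, every covering of $N\setminus W$ is trivial over $U\setminus W$ for a small neighbourhood $U$ of any point of $N\cap W$. Since $Y$ is normal, a connected open set stays connected when $W$ is removed. So every covering of $N\setminus W$ extends uniquely to $N$, and $\pi_1(N\setminus W)\to\pi_1(N)$ is bijective. Normality also shows that $\pi_1(N\setminus W)\to\pi_1(N\setminus W_0)$ is surjective. We obtain
\begin{equation}\label{iso}
\pi_1(N\setminus W)\simeq\pi_1(N\setminus W_0)\simeq\pi_1(N)\simeq\pi_1(N\cap W).
\end{equation}

\begin{Lemma}\label{nerve}
The coverings of $N\cap W$ correspond to the coverings of $M$. For $0<|u|<\varepsilon$, the coverings of $W_u=N\cap W\cap h^{-1}(u)$ correspond to the coverings of $\partial M$. These equivalences are compatible with restriction.
\end{Lemma}

\begin{proof}
Suppose that a space $Q$ is the union of closed, connected, simply connected subpolyhedra $Q_\beta$, indexed by $\beta\in\cF$. Suppose also that $Q_\beta\cap Q_{\beta'}$ equals $Q_{\beta\cup\beta'}$ when $\beta\cup\beta'$ is a cone, and is empty otherwise. A covering of $Q$ is trivial over each $Q_\beta$, and is recovered by gluing. Hence taking sections over the $Q_\beta$ identifies the coverings of $Q$ with the functors from $\cF$ to the category of sets and bijections.

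This applies to $N\cap W$ with the pieces $V(\beta)_\varepsilon$. It also applies to $|\cF|\simeq M$ with the cones $|\cF_{\ge\beta}|$.

The set $V(\beta)\cap h^{-1}(u)$ is empty for $\beta\notin\cF^0$. For $\beta\in\cF^0$ it is a complete toric variety, since $h$ is a product over $\mathbb C^*$. So the same argument, with $\cF^0$ in place of $\cF$, applies to $W_u$ and to $|\cF^0|\simeq\partial M$. On both sides, restriction of coverings is restriction of functors to $\cF^0$.
\end{proof}

Since $B\setminus{\rm Sing}\,X\simeq N\setminus W$, the isomorphisms (\ref{iso}) and Lemma~\ref{nerve} give $\preg(X,x)\simeq\pi_1(M)$.

The map $\rho:N\setminus W_0\to B\setminus\{x\}$ is proper and surjective, with connected fibres. So the coverings of $B\setminus\{x\}$ are the coverings of $N\setminus W_0$ that are trivial on every fibre. The fibres that are not points are connected components of the sets $W_u$, and each such component is a fibre. By (\ref{iso}) and Lemma~\ref{nerve}, these coverings correspond to the coverings of $M$ that are trivial on each component of $\partial M$. Hence $\ploc(X,x)\simeq\pi_1(\widehat M)$. This proves Theorem~\ref{Mfd} (2).

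\medskip

For the rest of this section, assume that $\partial M=\emptyset$. Then $N\cap W=W_0$, so $x$ is an isolated singular point. Shrink $X$ so that $W=W_0$, and put $Y^\circ=Y\setminus A$.

By (\ref{model}) with $J=\emptyset$, the pair $(Y^\circ,W\cap Y^\circ)$ is a toroidal embedding without self-intersection. Its strata in $W$ are the sets $O(\beta)\setminus A$ for $\beta\in\cF$. The cone of such a stratum is
\[
\Big\{(m,(m_v))\ \Big|\ m_v\ge0,\ \ \sum_{v\in\beta_i}m_v=m\ \text{ for all } i\Big\},
\]
which is the cone over $\beta_1\times\dots\times\beta_s$. So the cone complex of $Y^\circ$ is the cone over $M$.

Take a projective toroidal resolution of $Y^\circ$ \cite{KKMS}. By (\ref{crepant}), all its boundary divisors have discrepancy $-1$ over $X$, and their dual complex is a subdivision of $M$. Extend it to a log resolution of $(Y,W)$ without changing it over $Y^\circ$.

The divisor $A$ is Cartier and $(Y,W+A)$ is log canonical, so no log canonical centre of $(Y,W)$ lies in $A$. Therefore every stratum of the divisors of discrepancy $-1$ meets the preimage of $Y^\circ$, and the extension does not change the dual complex. This finishes the proof of Theorem~\ref{Mfd}. \qed

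\section{Proof of Theorem~\ref{Main} (3)}

Let $x\in X$ be an isolated log canonical singularity of dimension $n\le4$ with $\ploc(X,x)\simeq\mathbb Z^r$. We show that $r\le6$. We may assume $n\ge2$.

The index one cover is log canonical \cite[Proposition~5.20]{KM} and is \'etale outside $x$. Its group has finite index in $\mathbb Z^r$, so it is again isomorphic to $\mathbb Z^r$. We may thus assume that $\omega_X\simeq\cO_X$.

Replace $X$ by a small neighbourhood of $x$. Let $g:\widetilde X\to X$ be a log resolution that is an isomorphism outside $x$, and let $E=g^{-1}(x)_{\rm red}$. Write $\Lambda$ for the link. Log canonical singularities are Du Bois \cite{KoKo}, so by \cite{St}
\begin{equation}\label{DB}
(R^ig_*\cO_{\widetilde X})_x\simeq H^i(E,\cO_E)\simeq{\rm gr}_F^0H^i(E,\mathbb C)\qquad(i>0).
\end{equation}
Let $q_i$ be the dimension of this vector space.

The retraction of $\widetilde X$ to $E$ gives a ring homomorphism $H^*(E,\mathbb Q)\to H^*(\Lambda,\mathbb Q)$. It is bijective in degree one, because the classes of the components of $E$ are linearly independent in $H^2(E,\mathbb Q)$ by the negativity lemma. The mixed Hodge structure on $H^1(E)$ has only the types $(0,0)$, $(0,1)$ and $(1,0)$. Hence $r\le2q_1$.

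The second cohomology of $\pi_1(\Lambda)=\mathbb Z^r$ injects into $H^2(\Lambda,\mathbb Q)$. So the cup product $\bigwedge^2H^1(E,\mathbb Q)\to H^2(E,\mathbb Q)$ is injective. It is a morphism of mixed Hodge structures, and applying ${\rm gr}^0_F$ gives
\begin{equation}\label{ineq}
\binom{q_1}{2}\le q_2 .
\end{equation}

If $n=2$, then $q_2=0$.

If $n=3$, then $R^2g_*\cO_{\widetilde X}$ is dual to $\omega_X/g_*\omega_{\widetilde X}$. This module is cyclic, and it is killed by the maximal ideal because $\omega_X=g_*\omega_{\widetilde X}(E)$. So $q_2\le1$.

If $n=4$, the Grauert--Riemenschneider theorem gives $(R^ig_*\cO_{\widetilde X})_x\simeq H^{i+1}_x(\cO_X)$ for $i=1,2$. For a four-dimensional isolated normal singularity, $H^2_x(\cO_X)$ is the Matlis dual of $H^3_x(\omega_X)$ \cite{Sch}. Since $\omega_X\simeq\cO_X$, we get $q_2=q_1$.

In each case (\ref{ineq}) forces $q_1\le3$, and so $r\le6$. \qed

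\end{document}
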